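\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{volthm}{Theorem \ref{volume}}
\newtheorem*{knotthm}{Theorem \ref{noknot}}
\newtheorem*{linkthm}{Theorem \ref{bounded}}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\psl}{\mathrm{PSL}}
\newcommand{\vol}{\mathrm{vol}}

\title{Arithmetic knots and links in closed $3$--manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that there are closed hyperbolic $3$--manifolds which contain no arithmetic knot. This extends a result of Baker and Reid, whose examples are not hyperbolic. The main step is a bound for the volume of an arithmetic knot complement in terms of the volume of the ambient manifold. In the other direction, we show that there is a constant $C$ such that every closed orientable $3$--manifold contains an arithmetic link with at most $C$ components.
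\end{abstract}

\section{Introduction}

A link $L$ in a closed orientable $3$--manifold $M$ is \emph{arithmetic} if $M\setminus L\cong\HH^3/\Gamma$ with $\Gamma$ commensurable to a Bianchi group $\psl_2(\cO_d)$, where $\cO_d$ is the ring of integers of $\mathbb{Q}(\sqrt{-d})$. The figure-eight knot is arithmetic, and every $M$ is a cover of $S^3$ branched over it \cite{HLM}, so every $M$ contains an arithmetic link. The least number of components of such a link is the \emph{arithmetic number} $\cA(M)$. For background see \cite{MR} and the survey \cite{ReidSurvey}.

We begin from the following results of Reid \cite{Reid} and of Baker and Reid \cite{BR}.

\begin{thm}[Reid, Baker--Reid]\label{T:BR}
The figure-eight knot is the only arithmetic knot in $S^3$. There are lens spaces which contain no arithmetic knot.
\end{thm}

The obstruction in \cite{BR} depends on a bound for the length of the meridian, which the $2\pi$--Theorem supplies when $M$ is not hyperbolic. That work leaves two questions which, as far as we know, have remained open. Does every closed \emph{hyperbolic} $3$--manifold contain an arithmetic knot? Can $\cA(M)$ be arbitrarily large? We show that the answer to both is no.

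To state the first result, let $D_Q$ be the least common multiple of $1,\ldots,Q$. Surgery coefficients are always written in lowest terms.

\begin{thm}\label{noknot}
Let $J\subset S^3$ be a hyperbolic link other than the figure-eight knot, and let $M$ be obtained by surgery on $J$ with coefficients $p_i/q_i$. If every $q_i$ is divisible by $D_{40}$ and every $|p_i|+|q_i|$ is sufficiently large, then $M$ is hyperbolic and contains no arithmetic knot.
\end{thm}

Thus a positive proportion of the surgeries on any hyperbolic knot, other than the figure-eight knot, contain no arithmetic knot. In Section \ref{S:knots} we also give explicit hyperbolic manifolds with $\cA(M)=2$.

The proof uses an idea of Lakeland and Leininger \cite{LL}. To extend a systole bound for link complements from non-hyperbolic to hyperbolic ambient manifolds, they replaced the $2\pi$--Theorem by a volume inequality of Futer, Kalfagianni and Purcell \cite{FKP}: either some meridian is short, or $\vol(M\setminus L)$ is bounded in terms of $\vol(M)$. For an arithmetic knot, the isometric spheres at the maximal cusp identify the length of the meridian with the modulus of an element of $\cO_d$. Reduction modulo a prime factor of this element, as in \cite{Reid,BR}, turns a short meridian into a subgroup of small index in $\pi_1(M)$. This gives:

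\begin{thm}\label{volume}
Let $Q\geq 40$ be an integer, and let $M$ be a closed orientable $3$--manifold such that $\pi_1(M)$ has no proper subgroup of index at most $Q$. If $K\subset M$ is an arithmetic knot, then either $M\setminus K$ is the figure-eight knot complement, or $M$ is hyperbolic and
\[ \vol(M\setminus K)\leq\left(1-\frac{4\pi^2}{Q}\right)^{-3/2}\vol(M). \]
\end{thm}

One might hope to exclude arithmetic links with any given number of components in a similar way. Our last theorem shows that this is impossible. We write $|L|$ for the number of components of $L$.

\begin{thm}\label{bounded}
There is an arithmetic link $L_0\subset S^3$ such that every closed orientable $3$--manifold $M$ contains a link with at most $15|L_0|$ components whose complement is a finite cover of $S^3\setminus L_0$. In particular, $\cA(M)\leq 15|L_0|$ for all $M$.
\end{thm}

This should be compared with the universality of the figure-eight knot \cite{HLM}, and with Baker's theorem that every link in $S^3$ is a sublink of an arithmetic link \cite{Baker}. Neither gives a bound on the number of components. Our proof is constructive, but the resulting constant is very large and we do not estimate it.

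Section \ref{S:prelim} collects the results that we quote. We prove Theorem \ref{volume} in Section \ref{S:volume} and deduce Theorem \ref{noknot} in Section \ref{S:knots}. Section \ref{S:links}, which is independent of these two sections, contains the proof of Theorem \ref{bounded}.

\section{Preliminaries}\label{S:prelim}

All $3$--manifolds are connected and orientable. General references for the geometry below are \cite{BP,MR}.

Let $N=\HH^3/\Gamma$ have finite volume, with $\infty$ a parabolic fixed point, and let $H_\infty$ be the horoball above height $1$. An element of $\Gamma$ with lower left entry $c\neq0$ has an isometric sphere of radius $1/|c|$, and sends $H_\infty$ to a horoball of Euclidean diameter $1/|c|^2$. So if the largest isometric sphere has radius $1$, then $H_\infty$ projects to a maximal cusp. On this cusp, the slope represented by $z\mapsto z+x$ has length $|x|$. We need one result about very short slopes and one about long slopes.

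\begin{thm}[Adams \cite{Adams}]\label{waist}
If a maximal cusp of $N$ has a slope of length $1$, then $N$ is the figure-eight knot complement.
\end{thm}

\begin{thm}[\cite{FKP}, Theorem 1.1]\label{fkp}
If $N$ has one cusp, and $M$ is obtained by filling a slope of length $\ell>2\pi$ on the maximal cusp, then $M$ is hyperbolic and
\[ \vol(M)\geq\left(1-\frac{4\pi^2}{\ell^2}\right)^{3/2}\vol(N). \]
\end{thm}

Every hyperbolic Dehn filling of $N$ has smaller volume than $N$. We use Thurston's Dehn surgery theorem in the following form. Suppose the closed manifolds $M_j$ are fillings of $N$, and that on each cusp the filling slopes leave every finite set. Then $M_j$ is hyperbolic for large $j$, the cores of the filling solid tori are isotopic to closed geodesics whose lengths tend to $0$, and the lengths of all other primitive closed geodesics are bounded away from $0$. We also use Borel's theorem \cite{Borel} that only finitely many arithmetic hyperbolic $3$--manifolds have volume below a given bound.

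The rest of this section is needed only for Theorem \ref{bounded}. A \emph{labelling} of a link or tangle is a homomorphism from the fundamental group of its complement to a symmetric group which sends meridians to transpositions. A labelling determines a branched cover.

\begin{thm}[Hilden \cite{Hilden}, Montesinos \cite{Montesinos}]\label{HM}
Every closed orientable $3$--manifold is the $3$--fold branched cover determined by a labelled knot in $S^3$.
\end{thm}

We read braid words from left to right. A labelling of a braid is determined by the list of transpositions on its strands at the start. The generators change the labels in positions $i$ and $i+1$ by
\[ \sigma_i\colon(s,t)\mapsto(sts,s),\qquad \sigma_i^{-1}\colon(s,t)\mapsto(t,tst). \]
Note that the first entry of the image of $(s,t)$ under $\sigma_i^{-2}$ is $tst$. In a tangle we may also \emph{open an arc}, creating two adjacent strands with a common label that can be chosen freely, or \emph{close an arc}, joining two adjacent strands with equal labels.

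Say that two transpositions \emph{overlap} if they have exactly one letter in common. We use the standard covering moves (see \cite{Piergallini}):
\begin{enumerate}
\item delete $\sigma_i^{\pm2}$ where the labels in positions $i$ and $i+1$ are disjoint;
\item delete $\sigma_i^{\pm3}$ where these labels overlap.
\end{enumerate}
Each move takes place in a ball and changes no label outside it. The preimage of this ball is a disjoint union of balls both before and after the move, so the covering manifold does not change. Labelled tangles are \emph{equivalent} if they are related by these moves, their inverses, and isotopy fixing the boundary. The covering manifold is also unchanged if we add a new sheet, together with a split unknot whose label exchanges it with an old sheet, since this is a connected sum with $S^3$.

\section{Volume Bounds}\label{S:volume}

In this section we bound the volume of an arithmetic knot complement. We first put its group in a normal form. The following lemma is essentially in \cite{Reid,BR}; we include a proof.

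\begin{lem}\label{normal}
Let $K\subset M$ be an arithmetic knot, and suppose $\pi_1(M)$ has no subgroup of index $2$. Then $M\setminus K\cong\HH^3/\Gamma$ with $\Gamma<\psl_2(\cO_d)$ for some $d$. The meridian is represented by
\[ \mu=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad 0\neq x\in\cO_d, \]
and its length on the maximal cusp is $|x|$.
\end{lem}

\begin{proof}
Write $M\setminus K\cong\HH^3/\Gamma$ with $\Gamma$ commensurable to $\psl_2(\cO_d)$, and let $k=\mathbb{Q}(\sqrt{-d})$. The set of parabolic fixed points of $\Gamma$ is $\bP^1(k)$. Since $\Gamma$ preserves this set, it lies in $\mathrm{PGL}_2(k)$. Since there is only one cusp, $\Gamma$ is transitive on $\bP^1(k)$.

The determinant gives a homomorphism $\Gamma\to k^*/(k^*)^2$. It is trivial on parabolic elements, so it factors through $\pi_1(M)$, and is therefore trivial. Thus $\Gamma<\psl_2(k)$.

The lattice $\cO_d^2\subset k^2$ has only finitely many $\Gamma$--translates, and their sum $E$ is a $\Gamma$--invariant lattice. As $\cO_d$ is a Dedekind domain, $E=\cO_de_1\oplus\mathfrak{a}e_2$ for some basis $e_1,e_2$ of $k^2$ and some ideal $\mathfrak a$. An element of $\Gamma$ taking $ke_1$ to $ke_2$ gives an isomorphism $\cO_d\cong\mathfrak a$. Hence $E$ is free, and after a change of basis $\Gamma<\psl_2(\cO_d)$. A meridian fixing $\infty$ then has the stated form.

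Nonzero elements of $\cO_d$ have modulus at least $1$, so all isometric spheres have radius at most $1$. By transitivity, some element of $\Gamma$ sends $0$ to $\infty$. Its lower right entry is $0$, so its lower left entry is a unit and its isometric sphere has radius exactly $1$. Therefore $H_\infty$ projects to the maximal cusp.
\end{proof}

We can now prove the volume bound.

\begin{volthm}
Let $Q\geq 40$ be an integer, and let $M$ be a closed orientable $3$--manifold such that $\pi_1(M)$ has no proper subgroup of index at most $Q$. If $K\subset M$ is an arithmetic knot, then either $M\setminus K$ is the figure-eight knot complement, or $M$ is hyperbolic and
\[ \vol(M\setminus K)\leq\left(1-\frac{4\pi^2}{Q}\right)^{-3/2}\vol(M). \]
\end{volthm}

\begin{proof}
Take $\Gamma$, $\mu$ and $x$ as in Lemma \ref{normal}.

\medskip\noindent{\bf Case 1.} $x$ is a unit.

The meridian has length $1$, so $M\setminus K$ is the figure-eight knot complement by Theorem \ref{waist}.

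\medskip\noindent{\bf Case 2.} $x$ lies in a prime ideal $\fp$.

Let $q=|\cO_d/\fp|$, so that $q\leq|x|^2$. Reduction $\bP^1(k)\to\bP^1(\cO_d/\fp)$ is surjective and $\Gamma$--equivariant. Hence $\Gamma$ is transitive on the $q+1$ points of $\bP^1(\cO_d/\fp)$. The element $\mu$ acts trivially there, so the action factors through $\Gamma/\langle\!\langle\mu\rangle\!\rangle=\pi_1(M)$. A point stabilizer is a proper subgroup of $\pi_1(M)$ of index $q+1$. It follows that
\[ |x|^2\geq q\geq Q\geq 40>4\pi^2. \]
The meridian therefore has length at least $\sqrt Q>2\pi$, and Theorem \ref{fkp} gives the conclusion.
\end{proof}

Together with Borel's theorem, this has the following consequence.

\begin{cor}\label{finite}
Fix $V>0$, and consider the closed hyperbolic $3$--manifolds of volume at most $V$ whose fundamental groups have no proper subgroup of index at most $40$. The arithmetic knots in all of these manifolds have only finitely many complements, up to homeomorphism. \qed
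\end{cor}

\section{Knots in Manifolds}\label{S:knots}

To apply Corollary \ref{finite} we need many manifolds of bounded volume with no covers of small degree.

\begin{lem}\label{nocovers}
Let $M$ be obtained by surgery on a link in $S^3$ with coefficients $p_i/q_i$. If $D_Q$ divides every $q_i$, then $\pi_1(M)$ has no proper subgroup of index at most $Q$.
\end{lem}

\begin{proof}
Let $\pi_1(M)$ act on a set with at most $Q$ elements. Every permutation of this set has order dividing $D_Q$. If $m_i$ and $l_i$ are the meridian and longitude of the $i$th component, then the relation $m_i^{p_i}l_i^{q_i}=1$ shows that $m_i^{p_i}$ acts trivially. Since $p_i$ is prime to $D_Q$, so does $m_i$. The meridians normally generate $\pi_1(M)$, so the action is trivial.
\end{proof}

\begin{knotthm}
Let $J\subset S^3$ be a hyperbolic link other than the figure-eight knot, and let $M$ be obtained by surgery on $J$ with coefficients $p_i/q_i$. If every $q_i$ is divisible by $D_{40}$ and every $|p_i|+|q_i|$ is sufficiently large, then $M$ is hyperbolic and contains no arithmetic knot.
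\end{knotthm}

\begin{proof}
Hyperbolicity follows from the Dehn surgery theorem. If the second assertion fails, there is a sequence of such surgeries $M_j$, with $\min_i(|p_i|+|q_i|)\to\infty$, and arithmetic knots $K_j\subset M_j$. We have $\vol(M_j)<\vol(S^3\setminus J)$. By Lemma \ref{nocovers} and Corollary \ref{finite}, we may pass to a subsequence in which every $M_j\setminus K_j$ is the same manifold $N$. Then $M_j$ is the filling of $N$ along some slope $s_j$. The systole length of $M_j$ tends to $0$, so by Mostow rigidity no slope occurs infinitely often among the $s_j$.

Now apply the Dehn surgery theorem to both descriptions of $M_j$. For small $\varepsilon>0$ and large $j$, the union of the closed geodesics in $M_j$ of length less than $\varepsilon$ is isotopic both to $K_j$ and to the union of the cores of the surgery on $J$. Therefore $J$ is a knot and $S^3\setminus J\cong N$ is arithmetic. This contradicts Theorem \ref{T:BR}.
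\end{proof}

\noindent{\bf Example.} Let $M$ be $p/q$--surgery on the knot $5_2$, where $q$ is any nonzero multiple of $D_{300}$. We claim that $M$ is hyperbolic and $\cA(M)=2$.

The complement of $5_2$ has volume $2.828\ldots$. Its maximal cusp torus has area at least $\sqrt3/2$ and its meridian has length at most $2\pi$, so the slope $p/q$ has length at least $\sqrt3|q|/4\pi>100$. By Theorem \ref{fkp}, $M$ is hyperbolic and $2.8<\vol(M)<2.83$. Suppose $K\subset M$ is an arithmetic knot. The figure-eight knot complement has volume $2.029\ldots$, so Lemma \ref{nocovers} and Theorem \ref{volume} give
\[ 2.8<\vol(M\setminus K)<2.83\left(1-\frac{4\pi^2}{300}\right)^{-3/2}<3.6. \]
By Lemma \ref{normal}, the group of $K$ is a torsion-free subgroup of some $\psl_2(\cO_d)$. Its index is divisible by $6$, and by $12$ when $d=1$ or $3$, since these two Bianchi groups contain $A_4$. By Humbert's formula \cite{MR}, the covolume of $\psl_2(\cO_d)$ is $0.1691\ldots$ for $d=3$, is $0.3053\ldots$ for $d=1$, and exceeds $0.88$ otherwise. So $\vol(M\setminus K)$ is a multiple of $2.029\ldots$, a multiple of $3.663\ldots$, or greater than $5$. This is a contradiction. On the other hand, $5_2$ is a twist knot, so $M$ is a filling of the Whitehead link complement, which is arithmetic.

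\section{Links with Few Components}\label{S:links}

We now turn to the upper bound for $\cA(M)$.

\begin{linkthm}
There is an arithmetic link $L_0\subset S^3$ such that every closed orientable $3$--manifold $M$ contains a link with at most $15|L_0|$ components whose complement is a finite cover of $S^3\setminus L_0$.
\end{linkthm}

The cover is built in two steps. The first is cyclic of large degree and creates no new cusps, and the second has degree $15$.

\medskip\noindent{\bf Definition.} Let $\Lambda_0=\{(s,t)\in\bZ^2 : s+t\text{ is even}\}$ and $X=(\bR^2/\Lambda_0)\times(0,1)$, with coordinates $(x,y,z)$. For an odd integer $a>0$ and a prime $p$, let $\Lambda<\Lambda_0$ be generated by
\[ \lambda=(-1,a)\quad\text{and}\quad\eta=(0,2p), \]
and let $X_{a,p}=(\bR^2/\Lambda)\times(0,1)$ be the corresponding cover of $X$. We regard $X_{a,p}$ as the complement of a Hopf link in $S^3$ by collapsing the circles parallel to $\lambda$ at $z=0$ and the circles parallel to $\eta$ at $z=1$.

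\medskip
The theorem follows from one topological and one geometric statement.

\begin{prop}\label{periodic}
There is a link $J\subset X$, with no null-homologous component, which has the following property. Given a closed orientable $3$--manifold $M$, if $a$ is sufficiently large and $p$ is sufficiently large in terms of $a$, then $M$ is a $15$--fold cover of $S^3$ branched over the preimage of $J$ in $X_{a,p}\subset S^3$.
\end{prop}

\begin{prop}\label{sublink}
Let $A$ be an unknotted component of a link $J^*\subset S^3$. Then $J^*$ is a sublink of an arithmetic link whose other components all have nonzero linking number with $A$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{bounded}, assuming the propositions]
Identify $X$ with the complement of a Hopf link $A\cup A'$. Let $L_0$ be the arithmetic link given by Proposition \ref{sublink} for $J^*=J\cup A\cup A'$. Each component of $L_0$ lying in $X$ represents a nonzero class $(s,t)\in\Lambda_0=H_1(X)$.

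Given $M$, choose $a$ and then $p$ as in Proposition \ref{periodic}, so large that $a>|t|$ and $p>|t+as|$ for each of these finitely many classes. The map $(s,t)\mapsto(t+as)/2$ induces an isomorphism $\Lambda_0/\Lambda\cong\bZ/p$, and sends each class to a generator. So each of these components has connected preimage in $X_{a,p}$. The preimages, together with the Hopf link $S^3\setminus X_{a,p}$, form a link $L_1\subset S^3$ with $|L_1|=|L_0|$ whose complement covers $S^3\setminus L_0$.

By Proposition \ref{periodic}, $M$ is a $15$--fold cover of $S^3$ branched over a sublink of $L_1$. The preimage of $L_1$ in $M$ is the required link.
\end{proof}

To prove Proposition \ref{periodic} we construct a single tangle which, depending on its labelling, is equivalent to a positive crossing, a negative crossing, or no crossing. Braids are treated as circuits acting on labels in the work of Kuperberg and Samperton \cite{KS}; here we must also control the branched cover. The first step is a switch with two states. Consider the following lists of transpositions of $\{0,\ldots,4\}$, which differ only in the middle pair:
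\begin{align*}
c^+&=\big((01),(12),(12),(12),(23),(34)\big),\\
c^-&=\big((01),(12),(23),(23),(23),(34)\big).
\end{align*}

\begin{lem}\label{switch}
There is a $6$--strand braid $S$, inducing the same permutation as $\sigma_2$, which is equivalent to $\sigma_2$ when labelled by $c^+$ and to $\sigma_4^{-1}$ when labelled by $c^-$.
\end{lem}

\begin{proof}
Put
\[ g=\sigma_4\sigma_5\sigma_4^{-1},\qquad u=\sigma_2^3\,g\,\sigma_3^{-2}\sigma_2^{-2}\sigma_3^{2}\,g^{-1}. \]
The braid $\sigma_2^3$ fixes both lists, and $g$ acts by
\begin{align*}
c^+&\mapsto\big((01),(12),(12),(34),(14),(12)\big),\\
c^-&\mapsto\big((01),(12),(23),(24),(34),(23)\big).
\end{align*}
With the labelling $c^+$, both $\sigma_3^{-2}$ and $\sigma_3^2$ meet the disjoint labels $(12),(34)$ and may be deleted. As $g$ commutes with $\sigma_2$, what remains is $\sigma_2$. With the labelling $c^-$, we may delete $\sigma_2^3$. After $\sigma_3^{-2}$ the third label is $(34)$, so we may also delete $\sigma_2^{-2}$. What remains is trivial.

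Let $\bar u$ be obtained from $u$ by substituting $\sigma_{6-i}^{-1}$ for each $\sigma_i$. This substitution corresponds to reversing the order of the list of labels. Reversal, followed by renaming each letter $i$ as $4-i$, exchanges $c^+$ and $c^-$. Hence $\bar u$ is equivalent to the trivial braid for $c^+$ and to $\sigma_4^{-1}$ for $c^-$.

Finally, put $w=\sigma_5^{-2}\sigma_4^3\sigma_5^2$. For either list, the fifth label after $\sigma_5^{-2}$ is $(24)$, which overlaps the fourth. So $w$ is equivalent to the trivial braid in both cases.

It follows that each of $u,\bar u,w$ fixes both lists, and that $S=u\bar uw$ has the required equivalences. The braid $u$ induces the permutation of $\sigma_2$, while $\bar u$ and $w$ both induce that of $\sigma_4$.
\end{proof}

A \emph{string link} is a tangle in $D^2\times[0,1]$, without closed components, which joins each starting point to the corresponding end point. Take four strands labelled $(01),(12),(23),(34)$, open an arc in the middle, apply $S$, and close the middle arc. By Lemma \ref{switch} the result is a string link. It is equivalent to four straight strands whether the new arc is labelled $(12)$ or $(23)$, because the single remaining crossing can be removed by an isotopy.

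We now use fifteen letters $j_i$, with $1\leq j\leq3$ and $0\leq i\leq4$, and identify $j_1$ with $j$. A list of fourteen labels is \emph{admissible} if it consists of any two transpositions of $\{1,2,3\}$, followed by the three blocks
\begin{equation}\label{blocks}
(j_0\,j_1),\ (j_1\,j_2),\ (j_2\,j_3),\ (j_3\,j_4),\qquad j=1,2,3.
\end{equation}

\begin{lem}\label{gate}
There is a string link $G$ with fourteen strands such that, for every admissible list and every $\epsilon\in\{-1,0,1\}$, some labelling of $G$ starts with this list and is equivalent to $\sigma_1^\epsilon$.
\end{lem}

\begin{proof}
We first define a tangle $G_k$ for $k\in\{3,-2\}$. Open an arc in the middle of each of the three blocks. There are now twenty strands, and the $j$th new arc occupies positions $6j-1$ and $6j$. Put
\[ h_j=(\sigma_2\cdots\sigma_{6j-3})\,\sigma_{6j-2}^{-2}\,(\sigma_2\cdots\sigma_{6j-3})^{-1},\qquad h=h_1h_2h_3. \]
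Apply $h\sigma_1^kh^{-1}$. Then apply $S$ to each block of six strands and close its middle arc.

We may label the $j$th new arc either by $(j_1\,j_2)$, in which case we say it is \emph{on}, or by $(j_2\,j_3)$, in which case it is \emph{off}. The braid $h_j$ conjugates the second label by the label in position $6j-1$. It does not alter the first label or those beyond position $6j-1$. So if the first two labels are initially $s,t$, then after $h$ they are $s,t'$, where $t'$ is obtained from $t$ by replacing the letter $j$ by $j_2$ for each arc $j$ that is on.

If all three arcs are off, then the middle factor of each $h_j^{\pm1}$ meets disjoint labels. Deleting these factors shows that $h\sigma_1^kh^{-1}$ is equivalent to $\sigma_1^k$.

We can instead arrange that $\sigma_1^k$ may be deleted, so that $h\sigma_1^kh^{-1}$ is equivalent to the trivial braid. If $k=-2$, turn all the arcs on; then $s$ and $t'$ are disjoint. If $k=3$ and $s\neq t$, leave them all off. If $k=3$ and $s=t$, turn on just one arc $j$, where $j$ is a letter of $t$. In both of these cases $s$ and $t'$ overlap.

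With any of these choices, each block arrives at $S$ labelled by a copy of $c^+$ or $c^-$. Thus for every admissible list, $G_k$ has a labelling equivalent to $\sigma_1^k$ and a labelling equivalent to the trivial braid. Both end in an admissible list.

Let $G=G_3G_3G_{-2}G_{-2}$. This is a string link, since $h$ is a pure braid and the sum of the four exponents is even. The lemma follows from $1=3-2$ and $-1=3-2-2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{periodic}]
In $\bR^2\times(0,1)$ take the following lines parallel to the $y$--axis. The \emph{lower} lines are given by $x\in\bZ$, $z=\frac14$. The \emph{upper} lines are twelve lines with $\frac13\leq x\leq\frac23$, $z=\frac34$, and their integer translates. The boxes
\[ B_{ij}=\left[i-\tfrac14,i+\tfrac54\right]\times\left[j-\tfrac14,j+\tfrac14\right]\times\left[\tfrac18,\tfrac78\right],\qquad (i,j)\in\Lambda_0, \]
are disjoint, and each meets two lower lines and twelve upper lines.

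We identify each box, $\Lambda_0$--equivariantly, with a cylinder containing the trivial $14$--strand braid. We do this so that the base point of a cross-section is at $x=i-\frac14$, $z=\frac12$, the first two standard meridians encircle the lower lines within $z\leq\frac12$, and the other twelve encircle the upper lines within $z\geq\frac12$, $x\leq i+\frac7{10}$. Then $\sigma_1$ is a crossing of the two lower lines. Replace the contents of every box by $G$, and let $J$ be the image in $X$. Since $G$ is a string link, $J$ has thirteen components, each in the class $\pm(0,2)$.

Now fix $M$. By Theorem \ref{HM} and Alexander's theorem \cite{Alexander}, $M$ is the $3$--fold branched cover determined by a labelling of the closure of some $n$--strand braid $b$. Let $b_0$ be the braid in which the last strand passes over all the others to the first position. Write $b=b'b_0$, where $b'$ is a word of length $r$ in the $\sigma_i^{\pm1}$. Suppose that
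\[ a>2r+1\qquad\text{and}\qquad 2p>a(n+2). \]
The function $x+y/a$ descends to a fibration $\bR^2/\Lambda\to\bR/(2p/a)\bZ$. The preimage of $[0,n+2]$ is an annulus $F$ with core parallel to $\lambda$, and the rectangle $R=[\frac12,n+\frac12]\times[0,2r+1]$ embeds in $F$.

Form a link $J'\subset X_{a,p}$ from the preimage of $J$ by replacing each copy of $G$ by a braid, as follows. If the $k$th letter of $b'$ is $\sigma_i^\epsilon$, put $\sigma_1^\epsilon$ in the image of $B_{ij}$, where $j\in\{2k-1,2k\}$ has the parity of $i$. Put the trivial braid in every other box. Then $J'=J'_-\cup J'_+$, where $J'_-$ comes from the lower lines and $J'_+$ from the upper lines.

\medskip\noindent{\bf Claim.} $J'_-\subset S^3$ is the closure of $b$.

\medskip
Before any crossings are inserted, the lower lines project to a single curve $U$ parallel to $\eta$ on the torus $z=\frac14$. This curve is unknotted. View $F$ as lying in the same torus. Since $\lambda$ is the meridian of the solid torus $z\leq\frac14$, the annulus $F$ and two meridian discs bound a ball $P$ in that solid torus.

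The curve $U$ crosses $R$ in $n$ strands. Because $(i,a)\equiv(i+1,0)$ modulo $\Lambda$, the end of the $i$th strand is joined to the start of the next by an arc running once around $F$, for each $i<n$. Push the remaining arc of $U$, from the end of the last strand to the start of the first, slightly off $P$. The rest of $U$ is an embedded arc in $\partial P$ and $U$ is unknotted, so this arc is unknotted in the ball complementary to $P$. It may therefore be isotoped to run once around $F$, passing over the other $n-1$ connecting arcs. Inserting $b'$ in $R$ now gives, on the sphere $\partial P$, the standard diagram of the closure of $b'b_0$. This proves the claim.

\medskip
The image $W\subset S^3$ of the region $-\frac14\leq x\leq\frac7{10}$, $\frac12\leq z\leq1$ is a ball disjoint from $J'_-$. It contains $J'_+$ as an unlink of twelve parallel circles. Hence
\[ \pi_1(S^3\setminus J')=\pi_1(S^3\setminus J'_-)*\pi_1(W\setminus J'_+). \]
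Every box in $X_{a,p}$ is the image of some $B_{0j}$, so the circle $x=-\frac14$, $z=\frac12$ in $\partial W$ joins all of their base points. With these identifications, the twelve upper meridians of every box give the same free basis of the second factor, and the lower meridians lie in the first factor.

Label $J'_-$ by the labelling that gives $M$, and label this free basis by \eqref{blocks}. The twelve transpositions in \eqref{blocks} can be ordered so that each attaches one new sheet along a split unknot. So the resulting $15$--fold cover is still $M$. Each box starts with an admissible list, and Lemma \ref{gate} lets us replace the braid in it by an equivalent labelled copy of $G$. We obtain a labelling of the preimage of $J$ whose branched cover is $M$.
\end{proof}

It remains to prove Proposition \ref{sublink}. Without the condition on linking numbers it is Baker's theorem \cite{Baker}. That condition is essential for us, since a null-homologous component in $X$ would have $p$ lifts to $X_{a,p}$. We start from the well-known octahedral structure on the complement of three perpendicular families of lines in $\bR^3$, which comes from Thurston's description of the Borromean rings \cite{Thurston}.

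\begin{proof}[Proof of Proposition \ref{sublink}]
Alexander's braiding procedure \cite{Alexander} does not move a component that is already braided. So $J^*$ is the closure of a braid with $m+1$ strands, one of which closes up to $A$.

Put $n=2m+2$, and let $\Pi$ be the sphere obtained as the quotient of $\bR^2/2n\bZ^2$ by $\pm1$. Mark the image of $\bZ^2$. Among the marked points, let $o=(0,0)$ and $\omega=(n,n)$, and call the points $v_i=(2i,2i)$, $1\leq i\leq m$, \emph{selected}. For $0<j<n$, the \emph{row} and \emph{column} with index $j$ are the images of the lines $y=j$ and $x=j$. The \emph{horizontal} and \emph{vertical circles} are the images of the lines $y\in\bZ+\frac12$ and $x\in\bZ+\frac12$. All of these are simple closed curves separating $o$ from $\omega$.

A \emph{shift} of a row slides the band $|y-j|<\frac12$ along itself by one unit and fixes the rest of $\Pi$, interpolating in thin collars of the two adjacent circles. A \emph{horizontal move} is a shift of a row, a Dehn twist about a horizontal circle, or the identity. Define \emph{vertical moves} in the same way. Every move permutes the marked points and is the identity near $\omega$, so it defines a braid in the open disc $\Pi\setminus\{\omega\}$.

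Consider a sequence of moves of positive even length which are alternately horizontal and vertical. Any sequence can be put in this form by inserting identities. Glue copies of $\Pi\times[0,1]$ in a cycle by these moves, and remove the intervals over the marked points. At each gluing level, remove all the horizontal circles if the move is horizontal, and all the vertical circles otherwise. The result is the complement in $S^3$ of a link $L$, consisting of a closed braid, its axis, and the removed circles.

\medskip\noindent{\bf Claim.} $L$ is arithmetic.

\medskip
The unit squares of $\Pi$ divide each copy of $\Pi\times[0,1]$ into cubes. From each cube we have removed four parallel edges, a midline of the bottom face, and the perpendicular midline of the top face. What remains is an ideal octahedron. Its ideal vertices are the six removed segments, and its faces are the four sides and the four halves of the top and bottom.

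The collars may be absorbed into neighborhoods of the removed circles. Each gluing is then the identity or a unit translation on each remaining piece of its level, so it takes faces to faces. Every edge lies in a gluing level, with two octahedra on each side.

Give each octahedron the regular ideal metric, whose dihedral angles are $\pi/2$. The angle sum at each edge is $2\pi$. The horoballs at the vertices which pass through the midpoints of the edges match under all face identifications. So we obtain a complete hyperbolic structure on $S^3\setminus L$. Its group has finite covolume and preserves the tessellation of $\HH^3$ by regular ideal octahedra, whose orientation-preserving symmetry group is $\mathrm{PGL}_2(\cO_1)$. The claim follows.

\medskip
We next choose the moves so that $J^*\subset L$, with $A$ the closure of the strand at $o$. Forget all strands except $o$ and the selected ones. The group of braids on these $m+1$ points which fix the point $o$ is generated by the half twists along the segments $v_iv_{i+1}$ and the full twist along $ov_1$ (see \cite{KP}).

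To realize a half twist, use row shifts to move $v_i$ two units right and $v_{i+1}$ two units left. Then use column shifts to move the first of these points two units up and the second two units down. To realize the full twist, move $v_1$ along its row to $(-2,2)$, which equals $(2,-2)$ in $\Pi$, and then along its column to $(2,2)$. Each shift used here moves only one selected point. So some sequence of moves gives $J^*\subset L$.

The axis and the removed circles have linking number $\pm1$ with $A$. To deal with the other new components, let $v$ be a marked point which is not $o$, $\omega$ or selected. We find a sequence of moves giving a pure braid $\beta_v$ with two properties: it is trivial on $o$ and the selected points, and every strand winds a nonnegative number of times around $o$, with the strand of $v$ winding once.

\medskip\noindent{\bf Case 1.} $v$ lies on the image of $y=0$ or $x=0$.

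Use a Dehn twist, of the appropriate sign, about the circle $y=\frac12$ or $x=\frac12$ respectively. This circle bounds a disc in $\Pi\setminus\{\omega\}$ containing $o$ and $v$ but no selected point.

\medskip\noindent{\bf Case 2.} $v$ lies on a row or column containing no selected point.

Shift that row or column through one full turn in the positive direction.

\medskip\noindent{\bf Case 3.} $v$ lies on the row or column of some $v_i$.

By symmetry, assume it is the row. Shift the column of $v_i$ by one unit, so that $v_i$ moves to row $2i+1$. Then $v$ remains on row $2i$, unless $v=(2i,-2i)$, in which case it moves to row $2i-1$. Neither of these two rows now contains a selected point. Turn the row containing $v$ as in Case 2, and then undo the column shift.

\medskip
These cases cover every $v$. Append $\big(\prod_v\beta_v\big)^r$ to the sequence of moves. This does not change the sublink $J^*$, and it increases the linking number with $A$ of each new component of the closed braid by at least $r$. For large $r$ all of these linking numbers are positive.
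\end{proof}

Theorems \ref{noknot} and \ref{bounded} show that the largest value of $\cA(M)$ is finite, and is at least $2$ even among hyperbolic manifolds. Our arguments do not determine this value, and we know of no manifold with $\cA(M)>2$.

\medskip\noindent{\bf Question.} Does every closed orientable $3$--manifold contain an arithmetic link with at most two components?

\begin{thebibliography}{99}

\bibitem{Adams} C. Adams, \emph{Waist size for cusps in hyperbolic $3$-manifolds}, Topology \textbf{41} (2002), 257--270.

\bibitem{Alexander} J. W. Alexander, \emph{A lemma on systems of knotted curves}, Proc. Nat. Acad. Sci. USA \textbf{9} (1923), 93--95.

\bibitem{Baker} M. D. Baker, \emph{All links are sublinks of arithmetic links}, Pacific J. Math. \textbf{203} (2002), 257--263.

\bibitem{BR} M. D. Baker and A. W. Reid, \emph{Arithmetic knots in closed $3$-manifolds}, J. Knot Theory Ramifications \textbf{11} (2002), 903--920.

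\bibitem{BP} R. Benedetti and C. Petronio, \emph{Lectures on hyperbolic geometry}, Springer, 1992.

\bibitem{Borel} A. Borel, \emph{Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{8} (1981), 1--33.

\bibitem{FKP} D. Futer, E. Kalfagianni and J. S. Purcell, \emph{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. \textbf{78} (2008), 429--464.

\bibitem{Hilden} H. M. Hilden, \emph{Three-fold branched coverings of $S^3$}, Amer. J. Math. \textbf{98} (1976), 989--997.

\bibitem{HLM} H. M. Hilden, M. T. Lozano and J. M. Montesinos, \emph{On knots that are universal}, Topology \textbf{24} (1985), 499--504.

\bibitem{KP} A. Kent and D. Peifer, \emph{A geometric and algebraic description of annular braid groups}, Internat. J. Algebra Comput. \textbf{12} (2002), 85--97.

\bibitem{KS} G. Kuperberg and E. Samperton, \emph{Coloring invariants of knots and links are often intractable}, Algebr. Geom. Topol. \textbf{21} (2021), 1479--1510.

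\bibitem{LL} G. S. Lakeland and C. J. Leininger, \emph{Systoles and Dehn surgery for hyperbolic $3$--manifolds}, Algebr. Geom. Topol. \textbf{14} (2014), 1441--1460.

\bibitem{MR} C. Maclachlan and A. W. Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Graduate Texts in Mathematics 219, Springer, 2003.

\bibitem{Montesinos} J. M. Montesinos, \emph{Three-manifolds as $3$-fold branched covers of $S^3$}, Quart. J. Math. Oxford (2) \textbf{27} (1976), 85--94.

\bibitem{Piergallini} R. Piergallini, \emph{Four-manifolds as $4$-fold branched covers of $S^4$}, Topology \textbf{34} (1995), 497--508.

\bibitem{Reid} A. W. Reid, \emph{Arithmeticity of knot complements}, J. London Math. Soc. (2) \textbf{43} (1991), 171--184.

\bibitem{ReidSurvey} A. W. Reid, \emph{The geometry and topology of arithmetic hyperbolic $3$-manifolds}, in Topology, Complex Analysis and Arithmetic of Hyperbolic Spaces, RIMS K\^oky\^uroku, Kyoto, 2007.

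\bibitem{Thurston} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton University lecture notes, 1980.

\end{thebibliography}

\end{document}
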